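# Fast-forwarding the Heisenberg chain

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the periodic spin-1/2 Heisenberg chain can be exponentially fast-forwarded. A quantum computer can evolve $L$ spins for a time $t$, to error $\epsilon$, with a number of gates polynomial in $L$, $\log t$ and $\log(1/\epsilon)$. It can also prepare every Bethe eigenstate in polynomial time. The same holds for the integrable brick-wall circuit. We write inhomogeneous transfer matrices as traces of circuits, and use this to measure the fused transfer matrices at complex spectral parameters. The main step is to show that these measurements separate any two multiplets by an inverse polynomial. The proof rests on an orthogonality relation for pairs of solutions of the fusion hierarchy. It does not use the string hypothesis.

## 1 Introduction

The Heisenberg chain
$$
\mathbf H=\sum_{j=1}^L \mathbf P_{j,j+1},\qquad \mathbf P_{a,b}=\tfrac12(1+\vec\sigma_a\cdot\vec\sigma_b),\qquad L+1\equiv1,
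\tag{1.1}
$$
was solved by Bethe in 1931 [2]. The computational value of this solution has remained unclear. For free fermions, solvability gives a short circuit that diagonalises the Hamiltonian [5]. One can then prepare any eigenstate and reach exponentially long times at polynomial cost. For the Heisenberg chain, the algorithms known to us need a number of gates at least linear in time, or exponential in the number of spins. The known circuits for general Bethe states are exponential in the number of magnons. We remove both limitations.

The Floquet Baxterisation of Miao, Gritsev and Kurlov [1] places a circuit of R matrices inside a commuting family of inhomogeneous transfer matrices. We use this correspondence to treat the brick-wall circuit. Many members of the commuting family are traces of circuits, so a quantum computer can measure them. The inhomogeneities then serve as control parameters that remove the spins one at a time.

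**Summary of the main results.**

1. Polynomially many efficiently measurable transfer matrices separate all $SU(2)$ multiplets of the chain by an inverse polynomial (Theorem 1).
2. Given the label of any eigenstate, a classical computer finds its Baxter polynomial and energy to $b$ bits in time polynomial in $L$ and $b$. A quantum computer prepares the state in polynomial time (Theorem 2).
3. The evolution $e^{-\mathrm it\mathbf H}$, and the $t$-th power of the integrable brick-wall circuit, can be implemented with $\mathrm{poly}(L,\log t,\log(1/\epsilon))$ gates (Theorem 3).

Section 2 states the facts about the Bethe ansatz that we use, and Section 3 reviews earlier work. Section 4 constructs the circuits. The theorems are proved in Sections 5 and 6.

## 2 The fusion hierarchy

Fix $L\ge2$ and real inhomogeneities $z_1,\dots,z_L$ with $|z_j|\le Z$. Put $W(u)=\prod_j(u-z_j)$. Below, $C,c,\theta$ denote positive absolute constants, and "poly" denotes a quantity bounded by $(L+Z)^C$. Operators are bold and their eigenvalues are not.

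Let $\vec S_a$ be the spin operators on $\mathbb C^d$. The R matrix and the fused transfer matrices are
$$
\mathbf R_{a,j}(w)=w+\mathrm i\mathbf K_{a,j},\qquad \mathbf K_{a,j}=\vec S_a\cdot\vec\sigma_j+\tfrac12,\qquad \mathbf K_{a,j}^2=\tfrac{d^2}{4},
\tag{2.1}
$$
$$
\mathbf T_d(u)=\mathrm{Tr}_a\prod_{j=1}^L\mathbf R_{a,j}\big(u-z_j-\tfrac{\mathrm i}2\big).
\tag{2.2}
$$
Thus $\mathbf T_1=W$. We set $\mathbf T_0=0$ and $\mathbf T=\mathbf T_2$. These operators commute with each other and with $SU(2)$, and $\mathbf T_d(u)^\dagger=\mathbf T_d(\bar u)$ [12, 13]. Their eigenvalues are therefore real polynomials.

We use the completeness theorem in the following form [14, 15]. For $0\le M\le L/2$, the operators $\mathbf T(u)$ have simple joint spectrum on the highest-weight vectors of spin $L/2-M$. Each joint eigenspace of the chain is thus one irreducible *multiplet*. For its eigenvalue $T$, the Baxter equation
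$$
T(u)y(u)=W(u-\tfrac{\mathrm i}2)\,y(u+\mathrm i)+W(u+\tfrac{\mathrm i}2)\,y(u-\mathrm i)
\tag{2.3}
$$
has monic polynomial solutions $Q,P$ of degrees $M$ and $L+1-M$, with
$$
P(u+\tfrac{\mathrm i}2)Q(u-\tfrac{\mathrm i}2)-P(u-\tfrac{\mathrm i}2)Q(u+\tfrac{\mathrm i}2)=\mathrm i(L+1-2M)W(u).
\tag{2.4}
$$
Once the coefficient of $u^M$ in $P$ is set to zero, this gives a bijection between multiplets and solutions of (2.4).

With $x=u+\mathrm id/2$, the fused eigenvalues are [13]
$$
T_d(u)=\frac{P(x)Q(x-\mathrm id)-P(x-\mathrm id)Q(x)}{\mathrm i(L+1-2M)} .
\tag{2.5}
$$
They satisfy
$$
T(x)T_d(u)=W(x-\tfrac{\mathrm i}2)\,T_{d+1}(u+\tfrac{\mathrm i}2)+W(x+\tfrac{\mathrm i}2)\,T_{d-1}(u-\tfrac{\mathrm i}2),
\tag{2.6}
$$
$$
T_d(u+\tfrac{\mathrm i}2)T_d(u-\tfrac{\mathrm i}2)=T_{d+1}(u)T_{d-1}(u)+W(u+\tfrac{\mathrm id}2)W(u-\tfrac{\mathrm id}2).
\tag{2.7}
$$
Expanding (2.3) at large $u$ gives
$$
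T(u)=W(u+\tfrac{\mathrm i}2)+W(u-\tfrac{\mathrm i}2)+M(L+1-M)u^{L-2}+O(u^{L-3}).
\tag{2.8}
$$

We work with three normalised functions and the corresponding operators:
$$
\tau_d(w)=\frac{T_d(w+\frac{\mathrm i}2)}{W(w+\frac{\mathrm id}2)},\qquad
D_d(w)=\tau_d(w)\tau_d(\bar w),\qquad
Y_d(w)=\frac{T_{d+1}(w)T_{d-1}(w)}{W(w+\frac{\mathrm id}2)W(w-\frac{\mathrm id}2)} .
\tag{2.9}
$$
For $d\ge2$ they are regular in the strip $\mathcal S=\{|\mathrm{Im}\,w|\le\frac12\}$. Reality and (2.7) give
$$
|D_d(w)|=|1+Y_d(w)| .
\tag{2.10}
$$

Two dynamics belong to this family. If all $z_j=0$, then
$$
\mathbf H=L+\mathrm i\,\boldsymbol\tau_2'(0)\boldsymbol\tau_2(0)^{-1}.
\tag{2.11}
$$
If $L$ is even and the inhomogeneities alternate between $z_1$ and $z_2=z_1-\alpha$, then each of $\boldsymbol\tau_2(z_1)$ and $\boldsymbol\tau_2(z_2)$ is one layer of gates times the same shift [1]. With $\check{\mathbf R}=(1-\mathrm i\alpha\mathbf P)/(1-\mathrm i\alpha)$,
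$$
\mathbf U_{\rm F}=\prod_m\check{\mathbf R}_{2m-1,2m}\prod_m\check{\mathbf R}_{2m,2m+1}=\boldsymbol\tau_2(z_1)\boldsymbol\tau_2(z_2)^{-1}.
\tag{2.12}
$$

## 3 Overview of algorithms related to the Bethe ansatz

### 3.1 Fast-forwarding

General methods simulate (1.1) with $Lt\,\mathrm{polylog}(Lt/\epsilon)$ gates [6]. Atia and Aharonov [3] showed that exponential fast-forwarding is equivalent to exponentially precise energy measurement, and that a generic procedure would imply $\mathrm{BQP}=\mathrm{PSPACE}$. The known examples include commuting, quadratic and permutation-invariant Hamiltonians [3, 4]. We know of no earlier result for an interacting Bethe ansatz chain at arbitrary magnon number.

### 3.2 Preparation of Bethe states

The algorithm of [7] treats real Bethe roots, and its success probability falls factorially with the number of magnons [8]. The deterministic circuits of [9, 10] allow complex roots but have exponential cost at finite density.

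The closest earlier work is by Lutz, Piroli, Styliaris and Cirac [11]. They proposed adiabatic preparation with a parent Hamiltonian made of squared conserved charges. They proved its efficiency for the XY chain and gave numerical evidence for Richardson–Gaudin models. We use their parent Hamiltonian, with a different set of charges, and prove the required gap for the Heisenberg chain.

### 3.3 Other ingredients

That fused transfer matrices determine a thermodynamic macrostate is the string-charge duality [17]. Theorem 1 is a quantitative counterpart for individual eigenstates. Positivity of the R matrix between conjugate spectral parameters appears in [16]. Labelling solutions by sending the inhomogeneities to infinity in turn is done in [15]. Our orthogonality relation is modelled on the Hodge-type positivity used for real projective structures [18]. Moving a state by repeated measurements is a standard method [20].

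## 4 Transfer matrices as quantum circuits

For real $u$, the gate $\mathbf R_{a,j}(u-z_j)/(u-z_j+\mathrm id/2)$ is unitary by (2.1). Hence $\boldsymbol\tau_d(u)/d$ is the normalised partial trace of a circuit of $L$ gates.

At complex $w$ a single auxiliary space no longer gives unitary gates, but a conjugate pair does. For $d=2$ and $\kappa=\mathrm{Im}\,w$, the pair preserves the form $1+2\kappa\mathbf P_{a,b}$, which is positive when $|\kappa|<1/2$. The general case is as follows.

**Lemma 1.** *For $d\ge2$ and $|\mathrm{Im}\,w|<1/2$, the operator $\mathbf D_d(w)/d^2$ is the normalised partial trace of a product of $L$ unitary gates, each acting on $\mathbb C^d\otimes\mathbb C^d$ and one spin.*

*Proof.* Let $\boldsymbol\Pi_J$ project on total auxiliary spin $J$, and set
$$
\mathbf G=\sum_{J=0}^{d-1}g_J\boldsymbol\Pi_J,\qquad g_J=\prod_{k=1}^J\frac{k+2\kappa}{k-2\kappa}>0 .
\tag{4.1}
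$$
We absorb $z_j$ into $w$. Up to terms that commute with $\mathbf G$ and are even in $\kappa$, the product $\mathbf X=\mathbf R_{a,j}(w)\mathbf R_{b,j}(\bar w)$ equals
$$
-\mathrm i\big[\mathrm i\kappa(\vec S_a-\vec S_b)+\vec S_a\times\vec S_b\big]\cdot\vec\sigma_j .
$$
The vector $\vec S_a-\vec S_b$ changes $J$ by $\pm1$, and $[\vec S_a\cdot\vec S_b,\vec S_a-\vec S_b]=2\mathrm i\,\vec S_a\times\vec S_b$. Between spins $J-1$ and $J$, the relation
$$
\mathbf G\mathbf X=\mathbf R_{a,j}(\bar w)\mathbf R_{b,j}(w)\,\mathbf G
$$
therefore reduces to $g_J(J-2\kappa)=g_{J-1}(J+2\kappa)$, which holds.

Since $\mathbf R(w)(w-\mathrm i\mathbf K)=w^2+d^2/4$, it follows that $\mathbf X^\dagger\mathbf G\mathbf X=|w^2+d^2/4|^2\,\mathbf G$. Thus
$$
\frac{\mathbf G^{1/2}\,\mathbf X\,\mathbf G^{-1/2}}{(w+\mathrm id/2)(\bar w+\mathrm id/2)}
$$
is unitary. The factors $\mathbf G^{\pm1/2}$ cancel in the trace of the product over sites. ∎

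By (4.1), the condition number of $\mathbf G$ is at most $d^2/(1-2|\kappa|)$. We also obtain, for real $u$ and $w\in\mathcal S$,
$$
|\tau_d(u)|\le d,\qquad |D_d(w)|\le d^2,\qquad |Y_d(w)|\le d^2 .
\tag{4.2}
$$
The last bound follows from the maximum principle, because $|Y_d(u\pm\frac{\mathrm i}2)|=|\tau_{d+1}(u)\tau_{d-1}(u)|$.

**Lemma 2.** *For $k=1,2$, the $k$-th derivatives of $\tau_d(u)$ and $D_d(u+\mathrm i\kappa)$ in $u$, and those of $D_d$ in $\kappa\in[-\frac12,\frac12]$, are bounded by $Cd^2L^{2k}$.*

*Proof.* For $|\mathrm{Im}\,w|\le3/4$, each factor $\mathbf R_{a,j}(w-z_j)/(w-z_j+\mathrm id/2)$ has norm at most $C$. In either variable, the function therefore extends analytically to distance $1/4$ from a real unit segment, with bound $d^2C^L$. On the segment it is bounded by $d^2$.

At distance $r$ from the segment, the outer boundary has harmonic measure at most $C\sqrt r$. The two-constants theorem gives the bound $Cd^2$ for $r\le cL^{-2}$. Cauchy's estimate completes the proof. ∎

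## 5 Separation of the joint spectrum

Take two distinct multiplets, and mark the quantities of the second with a tilde. Put $\Delta=T-\tilde T$, which is a nonzero real polynomial, and
$$
\delta=\max_{2\le d\le\Lambda}\ \max\Big\{\sup_{\mathbb R}|\tau_d-\tilde\tau_d|,\ \sup_{\mathcal S}|D_d-\tilde D_d|\Big\}.
\tag{5.1}
$$

A small example shows the mechanism. For $L=3$ and $z_j=0$, the two doublets have
$$
T_d(u)=d\Big(u^3+\frac{d^2-1}{4}\,u\pm\frac{d^2-1}{4\sqrt3}\Big).
$$
For every $d\ge2$ these have opposite signs near $u=0$. We will show that such a disagreement is unavoidable for any pair with the same spin. In a long chain $T_d$ can be exponentially small on the real axis, so we must also show that the disagreement is visible in (5.1).

**Theorem 1.** *There is an absolute constant $C$ such that, with $\Lambda=(L+Z)^C$, any two distinct multiplets satisfy $\delta\ge(L+Z)^{-C}$.*

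Throughout this section $R=C_0L(L+Z)$, where $C_0$ is a large constant.

First suppose $M\ne\tilde M$. By (2.8), $\tau_2-\tilde\tau_2=a\,u^{-2}+O(u^{-3})$ with $|a|\ge1$. Each factor in $\boldsymbol\tau_2$ is within $2/|u-z_j+\mathrm i|$ of the identity, so the difference is analytic and bounded by $C$ for $|u|\ge R$. The remainder is then at most $CR^3/|u|^3$ for $|u|\ge2R$. Evaluating at $u=C'R^3$ with $C'$ large gives $\delta\ge1/\mathrm{poly}$.

From now on $M=\tilde M$. By (2.8), $\deg\Delta\le L-3$.

### 5.1 An orthogonality relation

For $d\ge1$ and $x=u+\mathrm id/2$ define
$$
\omega_d(u)=\frac{\Delta(x)\,T_d(u)}{W(x+\frac{\mathrm i}2)W(x-\frac{\mathrm i}2)},\qquad
\tilde\omega_d(u)=\frac{\Delta(x)\,\tilde T_d(u)}{W(x+\frac{\mathrm i}2)W(x-\frac{\mathrm i}2)} .
\tag{5.2}
$$
For $d=1$ the factor $W(u)$ cancels, and $\omega_1=\tilde\omega_1=\tau_2-\tilde\tau_2$. By (2.5), both functions are $O(|x|^{-2})$ at large $|x|$. Hence
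$$
N=\sup_{d\ge1,\ u\in\mathbb R}\max\{|\omega_d(u)|,|\tilde\omega_d(u)|\}
$$
is finite and positive.

**Lemma 3.** $\displaystyle\sum_{d\ge1}\int_{\mathbb R}\omega_d\,\overline{\tilde\omega_d}\,du=0$.

*Proof.* Set
$$
B_d(u)=\frac{\Delta(u-\frac{\mathrm id}2)\big[T_d(u)\tilde T_{d-1}(u-\frac{\mathrm i}2)-\tilde T_d(u)T_{d-1}(u-\frac{\mathrm i}2)\big]}{W(u+\mathrm i\frac{d-1}2)\,W(u-\mathrm i\frac{d-1}2)\,W(u-\mathrm i\frac{d+1}2)} .
$$
Multiply (2.6) by $\tilde T_d(u)$ and subtract the same expression with the two multiplets exchanged. Then multiply by $\Delta(\bar x)/|W(x+\frac{\mathrm i}2)W(x-\frac{\mathrm i}2)|^2$. The result is
$$
\omega_d(u)\overline{\tilde\omega_d(u)}=B_{d+1}(u+\tfrac{\mathrm i}2)-B_d(u).
\tag{5.3}
$$

We have $B_1=0$. For $d\ge2$, the function $B_d$ has no pole in $0\le\mathrm{Im}\,u\le\frac12$. When $d=2$, this is because $T_1(u-\frac{\mathrm i}2)$ cancels the only candidate.

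By (2.5), $T_d(u)$ is a polynomial in $(u,d)$ of degree $L+1$ whose top part depends only on $M$. The bracket in $B_d$ therefore has degree at most $2L+1$, and $B_d=O(|x|^{-2})$. We may shift the contour in (5.3), and the sum telescopes. Its partial sums equal $\int B_{d+1}\,du=O(1/d)$. ∎

### 5.2 Large spectral parameters

**Lemma 4.** *For $|x|\ge R$, both $|\omega_d(u)|$ and $|\tilde\omega_d(u)|$ are at most $CNR^3/|x|^2$.*

*Proof.* Let $m=\max_{|x|=R}|\Delta(x)|$. It is attained at a point $x_0$ with $\mathrm{Im}\,x_0\ge0$. Choose $d\ge2$ and real $u$ with $|u+\mathrm id/2-x_0|\le1$, and put $W_0=|W(u+\mathrm id/2)|$. By the choice of $R$, $|W|$ is comparable to $R^L$ within distance 3 of the circle.

We claim that some $x'=u'+\mathrm id'/2$, with $d'\ge1$ and $|x'-x_0|\le2$, satisfies $|T_{d'}(u')|\ge W_0/2$. If $|Y_d(u)|\ge1/2$, take $u'=u$ and one of $d'=d\pm1$.

Otherwise (2.10) gives $|T_d(u+\frac{\mathrm i}2)|\ge W_0/\sqrt2$. Bounding each factor in (2.2) gives $|T_d(w)|\le CdW_0$ for $|w-u|\le R/L$. On $|w-u|\le\frac12$, the function $T_d/W_0$ is therefore affine with real coefficients, up to an error $Cd(L/R)^2\le CL^2/R$. For large $C_0$, one of $u'=u\pm\frac12$ proves the claim with $d'=d$.

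By (5.2), $|\Delta(x')|\le CNR^L$. Bernstein's inequality gives $|\Delta(x_0)-\Delta(x')|\le CLm/R\le m/2$. Thus $m\le CNR^L$. Since $\deg\Delta\le L-3$,
$$
|\Delta(x)|\le CNR^3|x|^{L-3}\qquad(|x|\ge R).
$$
In the same region $|T_d(u)|,|\tilde T_d(u)|\le Cd|x|^L$ and $|W(x\pm\frac{\mathrm i}2)|\ge c|x|^L$. The lemma follows from $d\le2|x|$. ∎

### 5.3 The local estimate

**Lemma 5.** *If $\delta\le1$, then for $2\le d\le\Lambda$ and real $u$,*
$$
|\omega_d(u)-\tilde\omega_d(u)|^2\le(2dL)^C\,\delta^{\theta}N^2 .
$$

*Proof.* Let $\eta=C_1d^2L^2\sqrt\delta$ with $C_1$ large. We may assume $\eta\le1/4$, since otherwise the trivial bound $4N^2$ suffices.

*Step 1: bounds in a half-strip.* Define the rational functions
$$
E(w)=\frac{\Delta(w+\frac{\mathrm id}2)\,\Delta(w-\frac{\mathrm id}2)}{\prod_{s,s'=\pm1}W\big(w+\mathrm is\frac{d+s'}2\big)},
$$
$$
\Theta=E\,(T_d-\tilde T_d)^2,\qquad \Omega=E\,T_d^2,\qquad F(w)=Y_d(w-\tfrac{\mathrm i}2).
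$$
On the real axis, $\Theta=|\omega_d-\tilde\omega_d|^2$ and $\Omega=|\omega_d|^2$. By (4.2), $|F|\le d^2$ for $0\le\mathrm{Im}\,w\le1$.

The products $\Theta F$ and $\Omega F$ vanish at infinity and have no poles in $0\le\mathrm{Im}\,w\le\frac12$. For $d=2$, the factor $T_1(w-\frac{\mathrm i}2)$ in $F$ cancels the poles of $E$ on the upper edge. On that edge, $w=v+\frac{\mathrm i}2$, direct substitution gives
$$
|\Theta F|=|\omega_{d+1}(v)\,\omega_{d-1}(v)|\,|\tau_d(v)-\tilde\tau_d(v)|^2,\qquad
|\Omega F|=|\omega_{d+1}(v)\,\omega_{d-1}(v)|\,|\tau_d(v)|^2 .
$$
The three-lines theorem yields, throughout the half-strip,
$$
|\Theta F|\le4d^2N^2\,\delta^{4\,\mathrm{Im}\,w},\qquad |\Omega F|\le d^2N^2 .
\tag{5.4}
$$

*Step 2: relative accuracy.* Suppose that $|F|\le\frac12$ on the vertical segment from $w$ up to height $\frac12$. We claim that
$$
|\tilde T_d(w)-T_d(w)|\le\eta\,|T_d(w)| .
\tag{5.5}
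$$
Shift the segment down by $\mathrm i/2$, so that it ends on the real axis. On the shifted segment $|D_d|\ge\frac12$ by (2.10), and hence $|\tilde D_d|\ge\frac14$. At its real end $|\tau_d|^2\ge\frac12$, so there $|\tilde\tau_d/\tau_d-1|\le2\delta$.

Let $\partial$ be the holomorphic derivative. Since $\tau_d(\bar w)$ is antiholomorphic,
$$
\partial\log\frac{\tilde\tau_d}{\tau_d}=\frac{\partial\tilde D_d}{\tilde D_d}-\frac{\partial D_d}{D_d}.
$$
The difference $D_d-\tilde D_d$ is bounded by $\delta$, and Lemma 2 bounds its second derivatives. Interpolation gives $|\partial D_d-\partial\tilde D_d|\le CdL^2\sqrt\delta$. The right-hand side above is therefore at most $Cd^2L^2\sqrt\delta$. Integrating along the segment proves (5.5).

*Step 3: choice of scale.* Consider the cone $\mathcal C=\{|\mathrm{Re}\,w-u|\le\mathrm{Im}\,w\le\frac12\}$. Let $r$ be the greatest height of a point $w_0\in\mathcal C$ with $|F(w_0)|\ge\frac12$. If there is no such point, or if $r=0$, then (5.5) holds at $w=u$ and the lemma follows.

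Otherwise let $\mathcal B$ be the upper half-disc with centre $u$ and radius $s=\min(2r,\frac14)$. We select a subset $\mathcal E\subset\mathcal B$.

- If $r\le\frac18$, take the points of $\mathcal B\cap\mathcal C$ with height above $r$. There (5.5) applies, so $|\Theta F|\le\eta^2|\Omega F|\le\eta^2d^2N^2$.
- If $r>\frac18$, take the points of $\mathcal B$ with height above $\frac18$. There (5.4) gives $|\Theta F|\le4d^2N^2\sqrt\delta$.

In either case $\mathcal E$ fills a fixed positive fraction of $\mathcal B$, and $|\Theta F|\le Cd^6L^4N^2\sqrt\delta$ on $\mathcal E$. On the rest of $\mathcal B$ we have $|\Theta F|\le4d^2N^2$.

The function $\log(d^2/|F|)$ is nonnegative and superharmonic in $0<\mathrm{Im}\,w<1$. It is at most $\log(2d^2)$ at $w_0$. By Appendix A, its mean over $\mathcal B$ is at most $C\log(2d^2)$.

Finally, $\Theta$ is analytic in the full disc and $|\Theta(\bar w)|=|\Theta(w)|$. Writing $\langle\cdot\rangle$ for the area mean over $\mathcal B$, subharmonicity gives
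$$
\log\Theta(u)\le\langle\log|\Theta F|\rangle+\langle\log(1/|F|)\rangle\le\log N^2+C\log(2dL)+\theta\log\delta .\qquad∎
$$

### 5.4 Proof of Theorem 1

Each $\omega_d$ and $\tilde\omega_d$ has at most $2L$ poles, all with imaginary part at most $-\frac12$. It is therefore bounded by $N$ in the upper half-plane. After multiplication by the Blaschke product of its poles, it is bounded by $N$ in the lower half-plane too. Hence it is bounded by $CN$ for $|\mathrm{Im}\,w|\le1/(8L)$, and its derivative on the real axis is at most $CLN$.

One of these functions exceeds $N/2$ somewhere. Lemma 3 then gives
$$
\sum_d\int|\omega_d-\tilde\omega_d|^2\,du=\sum_d\int\big(|\omega_d|^2+|\tilde\omega_d|^2\big)\,du\ge\frac{cN^2}{L}.
\tag{5.6}
$$

By Lemma 4, the region $|x|>\Lambda/2$ contributes at most $CN^2R^6/\Lambda^2$ to the left-hand side. Choose $\Lambda=C_2LR^3$ with $C_2$ large, so that this is less than half the lower bound. The term $d=1$ vanishes. If $\delta\le1$, Lemma 5 bounds the rest by $\Lambda^2(2\Lambda L)^C\delta^\theta N^2$. Dividing by $N^2$ gives $\delta\ge1/\mathrm{poly}$. Increasing $\Lambda$ can only increase $\delta$, which completes the proof. ∎

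### 5.5 A finite set of measurements

Each normalised factor in $\boldsymbol\tau_d(w)$ is within $d/|w-z_j+\mathrm id/2|$ of the identity. The suprema in (5.1) may therefore be restricted to $|\mathrm{Re}\,w|\le\mathrm{poly}$. By Lemma 2, they may then be replaced by maxima over a grid of polynomial size with $|\mathrm{Im}\,w|\le\frac12-1/\mathrm{poly}$, at the cost of a factor of two. The grid depends only on $L$ and $Z$.

Let $\{\mathbf A_\mu\}$ consist of the Hermitian and anti-Hermitian parts (the latter divided by $\mathrm i$) of $\boldsymbol\tau_d/d$ and $\mathbf D_d/d^2$ on this grid. These are commuting Hermitian contractions. Their eigenvalue vectors on distinct multiplets differ, in some coordinate, by at least $\gamma=1/\mathrm{poly}$. We also include the squared total spin, divided by $L^2$.

A normalised partial trace is a matrix element in a maximally entangled ancilla state. By Section 4, each $\mathbf A_\mu$ is thus a block of a circuit of polynomial size. The gates act on spaces of polynomial dimension and can be compiled efficiently. Hamiltonian simulation from such a block [19], followed by phase estimation [22], records all the eigenvalues to accuracy $\gamma/10$. The cost is polynomial in $L+Z$ and $b$ for error $2^{-b}$.

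Up to this error, the procedure is an isometry
$$
|\psi\rangle\mapsto\sum_a\boldsymbol\Pi_a|\psi\rangle\otimes|r_a\rangle ,
\tag{5.7}
$$
where $\boldsymbol\Pi_a$ projects on the multiplet $a$ and the records $|r_a\rangle$ have disjoint supports. We call (5.7) a *multiplet measurement*.

## 6 Bethe states and fast-forwarding

### 6.1 Removing one spin

For $2\le\ell\le L$, consider the chain formed by the first $\ell$ spins, with inhomogeneities $(z_1,\dots,z_{\ell-1},\xi)$. We move $\xi$ from $z_\ell$ to $+\infty$. As a coordinate on this path we use $\xi$ for $\xi\le R_1$ and $1/\xi$ for $\xi\ge R_1$.

**Lemma 6.** *For a suitable $R_1=\mathrm{poly}$, the following hold.*

1. *A multiplet measurement of polynomial cost exists at every point of the path, including $\xi=\infty$.*
2. *At $\xi=\infty$, the multiplets are obtained by coupling a multiplet of the first $\ell-1$ spins to the last spin.*
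3. *Around each point, every multiplet projector extends analytically, with norm at most 2, to a polydisc of radius $1/\mathrm{poly}$ in the path coordinate and in $z_1,\dots,z_{\ell-1}$. The polydisc around $\xi=\infty$ contains $|1/\xi|\le2/R_1$.*

*Proof.* On a fixed grid, the gates are analytic in the inhomogeneities, with derivatives bounded by poly. This uses the bound on the condition number of $\mathbf G$. For $|\xi|\ge\mathrm{poly}$, the gate at site $\ell$ is analytic in $1/\xi$ and within $\mathrm{poly}/|\xi|$ of the identity. The $\mathbf A_\mu$ therefore have analytic extensions with polynomially bounded derivatives, and these extensions still commute with $\mathbf T(u)$.

For large $\xi$, use the grid of the $(\ell-1)$-site chain, together with the total spin of $\ell$ sites. At $\xi=\infty$ the transfer matrices reduce to those of $\ell-1$ sites. They separate the multiplets of that chain by Theorem 1, and the total spin separates the two ways of adding the last spin. The separation persists for $\xi\ge R_1$ if $R_1$ is a large enough polynomial. For $\xi\le R_1$, apply Section 5.5 with $Z$ replaced by $R_1$. This proves the first two statements.

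Now fix a multiplet at a point of the path, with eigenvalues $\lambda_\mu$. The parent Hamiltonian $\sum_\mu(\mathbf A_\mu-\lambda_\mu)^2$ has this multiplet as its kernel and has gap at least $\gamma^2$. On a polydisc of radius $1/\mathrm{poly}$ it changes by at most $\gamma^2/4$. Its Riesz projector for the circle of radius $\gamma^2/2$ is analytic there and has norm at most 2. This projector has constant rank and commutes with $SU(2)$ and $\mathbf T(u)$, so it continues the multiplet. Enlarging $R_1$ if necessary gives the last statement. ∎

Following these paths for $\ell=L,L-1,\dots,2$ assigns to each multiplet its sequence of intermediate spins,
$$
a=(S_1,\dots,S_L),\qquad S_1=\tfrac12,\qquad S_\ell=S_{\ell-1}\pm\tfrac12\ge0 .
\tag{6.1}
$$
Every such sequence occurs exactly once. We call it the *label* of the multiplet.

Divide a path into $K$ steps of size at most $\mathrm{poly}/K$, and make a multiplet measurement after each step. By Lemma 6 and Cauchy's estimate, consecutive projectors differ by at most $\mathrm{poly}/K$. The probability of leaving the branch in one step is at most the square of this. For a polynomial $K$, the state therefore follows its branch through all $L-1$ paths with probability at least $1/2$. This holds in either direction.

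### 6.2 Preparation of eigenstates

In the following, the digits of $z_j$ and $\alpha$ are assumed to be efficiently computable. All circuits consist of one- and two-qubit gates and are generated in classical polynomial time.

**Theorem 2.** *Let a label $a$ be given.*

1. *A classical algorithm computes the coefficients of its polynomials $P$, $Q$ and $T$ to $b$ bits, in time polynomial in $L+Z$ and $b$.*
2. *For each allowed value of $S^z$, a quantum algorithm prepares the corresponding eigenstate to error $\epsilon$, in time polynomial in $L+Z$ and $\log(1/\epsilon)$.*

*Proof.* The first statement is proved in Appendix B.

For the second, prepare the Schur basis state with intermediate spins (6.1) and the required $S^z$ [21]. For $\ell=2,\dots,L$, move $\xi$ from $\infty$ to $z_\ell$ by repeated measurements. These are $SU(2)$-invariant operations on the first $\ell$ spins, so they preserve $S_\ell,\dots,S_L$ and $S^z$. By Lemma 6, a successful stage ends in the initial multiplet of the next stage.

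With probability at least $1/2$, the final state is the required one. We recognise success by comparing the last record with the eigenvalues computed in the first statement. It suffices to repeat the procedure $O(\log(1/\epsilon))$ times. ∎

### 6.3 Evolution for exponentially long times

**Theorem 3.** *For the Hamiltonian (1.1), the operator $e^{-\mathrm it\mathbf H}$ can be implemented to operator-norm error $\epsilon$ with a number of gates and ancillas polynomial in $L$, $\log(2+|t|)$ and $\log(1/\epsilon)$. The same holds for $\mathbf U_{\rm F}^{\,t}$ with integer $t$, with an additional polynomial dependence on $|\alpha|$.*

*Proof.* Take all $z_j=0$. Let $\mathbf V$ be the following isometry, with all measurements performed coherently and all records kept.

1. Make a multiplet measurement on the input.
2. For $\ell=L,\dots,2$, move $\xi$ from $z_\ell$ to $\infty$ by repeated measurements. Copy the observed spins $S_\ell$ into a label register.
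3. If the label is valid, compute its eigenvalues by Theorem 2. Accept if they agree with the first record to within $\gamma/2$.

We first treat the measurements as exactly of the form (5.7). Let $\mathbf E$ project on acceptance. An input in the multiplet $a$ is accepted with probability at least $1/2$. By Theorem 1, it can be accepted only with the label $a$.

Different multiplets leave first records with disjoint supports, and $\mathbf E$ is diagonal in the records. Hence $\mathbf V^\dagger\mathbf E\mathbf V$ commutes with every $\boldsymbol\Pi_a$ and is at least $1/2$. The isometry
$$
\mathbf V_1=\mathbf E\mathbf V\,(\mathbf V^\dagger\mathbf E\mathbf V)^{-1/2}
$$
therefore writes the correct label with certainty. Singular vector transformation [19] implements this polar factor to error $\epsilon/10$, with $O(\log(1/\epsilon))$ uses of the circuit for $\mathbf V$ and of its inverse.

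By (2.11), the energy of the multiplet $a$ is $E_a=\mathrm iT'(\frac{\mathrm i}2)/T(\frac{\mathrm i}2)$, where $|T(\frac{\mathrm i}2)|=1$. Theorem 2 computes it from the label to $O(\log((2+|t|)/\epsilon))$ bits. We can thus apply the operator $\boldsymbol\Phi$ that multiplies the label $a$ by $e^{-\mathrm itE_a}$. Since
$$
\boldsymbol\Phi\,\mathbf V_1=\mathbf V_1\,e^{-\mathrm it\mathbf H},
$$
running the circuit for $\mathbf V_1$ backwards leaves the evolved state and resets the ancillas.

The whole algorithm uses polynomially many measurements, and the cost of each is polynomial in the logarithm of its inverse error. Their errors can therefore be made to sum to less than $\epsilon/10$.

For the circuit, use alternating inhomogeneities and compute the eigenphase from (2.12). ∎

**Remark.** We have not optimised the degrees of the polynomials, and they are large. The advantage over standard simulation begins only when $t$ exceeds a power of $L$, so there is no conflict with light-cone lower bounds.

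## 7 Conclusion

We have shown that the Heisenberg chain and its integrable circuit can be exponentially fast-forwarded, and that all their Bethe states can be prepared efficiently. Expectation values of local observables at exponentially long times can therefore be estimated in quantum polynomial time, for any efficiently preparable initial state.

The proof uses integrability in three ways. The Yang–Baxter equation turns the fused transfer matrices into circuits. The fusion hierarchy separates their eigenvalues. The Wronskian equation then converts a label into an exponentially precise energy. The last two steps require more than the existence of commuting transfer matrices. Extending them to the XXZ chain and to nested Bethe ansatz models remains open, as does finding circuits of practical size.

## Appendix A: An estimate for superharmonic functions

Let $v\ge0$ be superharmonic in $0<\mathrm{Im}\,w<1$. Suppose that $|\mathrm{Re}\,w_0-u|\le\mathrm{Im}\,w_0=r\le\frac12$, and let $s=\min(2r,\frac14)$. We show that the mean of $v$ over the upper half-disc with centre $u$ and radius $s$ is at most $Cv(w_0)$.

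The mean of $v$ over a disc in the strip is at most its value at the centre. Any sub-disc of comparable radius therefore contains a point where $v$ is at most a constant times that value. A chain of boundedly many discs gives a point $w_1$ with $|w_1-u-2\mathrm is|\le s/4$ and $v(w_1)\le Cv(w_0)$.

For $0<y<s$, the value $v(w_1)$ dominates the Poisson integral of $v$ over the lower edge of the strip $y<\mathrm{Im}\,w<1$. The Poisson kernel is at least $c/s$ on $|\mathrm{Re}\,w-u|\le s$. Hence
$$
\int_{u-s}^{u+s}v(u'+\mathrm iy)\,du'\le Cs\,v(w_0).
$$
Integrating over $y$ proves the claim.

## Appendix B: Solving the Wronskian equation

We prove the first statement of Theorem 2. A quantity is called *controlled* if it is at most $2^p$, with $p$ polynomial in $L+Z+b$. For a chain of $\ell$ sites, let $y\in\mathbb C^\ell$ be the free coefficients of $P$ and $Q$. Equation (2.4) is a square quadratic system $\mathcal W(y)=W$.

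**Analytic branches.** By Lemma 6, the eigenvalue $T$ is analytic on the stated polydiscs, at finite $\xi$. Its coefficients are controlled whenever $\xi$ is. By (2.8), the right-hand side of (2.3) minus its left-hand side sends $u^k$ to
$$
(k-M)(\ell+1-M-k)\,u^{k+\ell-2}+\text{lower terms}.
$$
Solving this triangular recursion expresses $y$ as a polynomial in the coefficients of $T$ and $W$. So $y$ is analytic and controlled on the same domains. The identity $\mathcal W(y)=W$ extends to them from real inhomogeneities.

**The Jacobian.** By Cauchy's estimate, $\partial y/\partial z$ is controlled. We may therefore perturb the $z_j$ by an exponentially small amount without changing the label or the first $b$ bits of the answer. Do so to make them distinct rationals with controlled inverse distances. We also choose the points of each path away from the other $z_j$.

The columns of $\partial W/\partial z$ are the polynomials $-W(u)/(u-z_j)$. Its inverse is controlled, by Lagrange interpolation. Hence so is
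$$
(D\mathcal W)^{-1}=\frac{\partial y}{\partial z}\Big(\frac{\partial W}{\partial z}\Big)^{-1}.
$$
Since $\mathcal W$ is quadratic, Newton's method converges quadratically from within an inverse controlled distance of the solution.

**Following a path.** Suppose that $y$ is known at one point to the accuracy needed by Newton's method. Refine it, and compute polynomially many Taylor coefficients in $\xi$. Each coefficient requires one linear solve with $D\mathcal W$ and amplifies errors by a controlled factor, so polynomial precision suffices.

At half the radius of analyticity, the truncated series lands in the Newton basin of the next point. For $\xi\ge R_1$ the radius is at least $\xi/2$, so each step can multiply $\xi$ by $3/4$. For $\xi\le R_1$ the steps have size $1/\mathrm{poly}$. Polynomially many steps thus lead from any controlled $\xi$ to $z_\ell$. Newton's method removes the accumulated error at every step.

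**Starting a path.** For one site, $Q=1$ and $P=u^2-2z_1u$. Suppose the solution $(P_0,Q_0)$ for $\ell-1$ sites is known, with degrees $m=\ell-M_0$ and $M_0$, and with polynomial $W_0$. Put $s=1/\xi$ and consider
$$
P(u+\tfrac{\mathrm i}2)Q(u-\tfrac{\mathrm i}2)-P(u-\tfrac{\mathrm i}2)Q(u+\tfrac{\mathrm i}2)=\mathrm i(m-M_0)\,W_0(u)\,(1-su).
\tag{B.1}
$$
Keep the coefficient of $u^{M_0}$ equal to 1 in $Q$ and to 0 in $P$, and let the coefficient of $u^m$ in $P$ vary. If $S_\ell=S_{\ell-1}+\frac12$, allow an additional term $u^{m+1}$ in $P$. Otherwise allow an additional term $u^{M_0+1}$ in $Q$. This gives $\ell+1$ equations in $\ell+1$ unknowns, solved at $s=0$ by $(P_0,Q_0)$.

At $s=0$ the Jacobian is block triangular. Its diagonal blocks are:

- $\mathrm i(m+1-M_0)$ or $\mathrm i(m-M_0-1)$, from the coefficient of $u^\ell$, which is nonzero for a valid label;
- $\mathrm i(m-M_0)$, from the coefficient of $u^{\ell-1}$;
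- a nonzero multiple of the Jacobian for $\ell-1$ sites.

Its inverse is controlled. Newton's method therefore solves (B.1) for $0<s\le2^{-p_0}$, with $p_0$ polynomial. The bound on $p_0$ uses only the Jacobian at the end of the previous path, so it does not compound with $\ell$.

For $s>0$ the additional coefficient is nonzero. After normalisation we obtain a solution of (2.4) with spin $S_\ell$, and hence a multiplet, by completeness. It depends continuously on $s$, and its eigenvalues $\tau_d$ tend to those of $(P_0,Q_0)$ as $s\to0$. It is therefore the branch specified by the label. Follow it from $\xi=2^{p_0}$ to $z_\ell$, and repeat for $\ell=2,\dots,L$. This yields $P$ and $Q$, and (2.5) yields $T$. ∎
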